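\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,a4wide,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\ppp}{\mathfrak{p}}
\newcommand{\qqq}{\mathfrak{q}}
\newcommand{\nnn}{\mathfrak{n}}
\newcommand{\bbb}{\mathfrak{b}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\iii}{\mathrm{i}}
\newcommand{\bs}{\backslash}
\newcommand{\modulus}{\pmb{\delta}}
\newcommand{\Hecke}{\mathcal{H}}
\newcommand{\Maj}{\mathcal{M}}
\newcommand{\prms}{\mathbf{P}}
\newcommand{\Test}{C_c^\infty(G_\infty//\K_\infty)}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\pl}{\operatorname{pl}}
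\newcommand{\fin}{\operatorname{fin}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Weyl law beyond the H\"ormander bound]{On the Weyl law beyond the H\"ormander bound for congruence quotients over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a $d$-dimensional congruence quotient attached to an absolutely almost simple group $G$ over a number field,
and let $n$ be the number of irreducible factors of the underlying symmetric space.
We show that for almost every invariant metric, the remainder term in the Weyl law for cusp forms is $O(T^{d-cn+\epsilon})$,
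where $c>0$ depends only on the Dynkin type of $G$.
For $n>1/c$ this improves on H\"ormander's bound $O(T^{d-1})$ by a power, and H\"ormander's bound itself holds for every invariant metric.
All exceptional groups are included.
For compact quotients, and for $\SL_N$ with $n\ge2$, one can take $c=\frac12$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $N(T)$ be the number of Laplace eigenvalues $\le T^2$ on a closed Riemannian manifold $X$ of dimension $d$.
By a theorem of H\"ormander \cite{Ho},
\begin{equation} \label{eq: hormander}
N(T)=\frac{\vol(X)}{(4\pi)^{d/2}\Gamma(\frac d2+1)}T^d+O(T^{d-1}).
\end{equation}
In non-positive curvature, B\'erard \cite{Be} reduced the remainder to $O(T^{d-1}/\log T)$, and Canzani--Galkowski \cite{CG}
obtained logarithmic gains in many other situations.
Gains by a power of $T$ are much rarer. They are known for instance for flat tori, for products of spheres \cite{IW},
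and for products with a factor that already has such a gain \cite{HST}.
To our knowledge, no such gain has been established for any irreducible locally symmetric space of non-compact type.
The obstacle is the exponential growth of the fundamental group.
It confines the use of the trace formula to times $O(\log T)$, so that the spectrum is not resolved below the scale $1/\log T$.

If $X$ is a non-compact congruence quotient and one counts cusp forms, then even \eqref{eq: hormander} is open in general,
because of the continuous spectrum.
The main term was obtained by Selberg \cite{Se} for $\SL_2$ over $\Q$, by Efrat \cite{Ef} for Hilbert modular groups,
by Miller \cite{Mi} and M\"uller \cite{Mu} for $\SL_3$ and $\SL_N$, and by Lindenstrauss--Venkatesh \cite{LV} with a general method.
For $\SL_N$ over $\Q$, Lapid--M\"uller \cite{LM} proved \eqref{eq: hormander} up to logarithms.
Finis--Matz \cite{FM} proved it (with a logarithmic loss in types $A_1$ and $A_2$) for the split groups over $\Q$ that have property (TWN+) of \cite{FL1}.
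This property is an estimate for the normalizing factors of intertwining operators.
Its known proofs go through automorphic $L$-functions, and it is open for split groups of type $E_7$ and $E_8$, among others.
Without any input on $L$-functions, Finis--Lapid \cite{FL2} obtained the remainder $O(T^{d-\delta})$, with a small $\delta>0$,
for all simple Chevalley groups over $\Q$. Their paper is our starting point.

\subsection{}
We will see that over number fields the exponent $\delta$ can be made larger than $1$, and indeed arbitrarily large.

Let $G$ be an absolutely almost simple group over a number field $F$, not necessarily split or isotropic.
Let $S$ be the set of archimedean places $v$ at which $G_v=G(F_v)$ is non-compact, and assume that $n=\abs{S}\ge1$.
If $G$ is isotropic, then $S$ contains all archimedean places, so that $n\ge\frac12[F:\Q]$.
For a compact open subgroup $K$ of $G(\A_{\fin})$ put
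\[
X_K=G(F)\bs G(\A)/\K_\infty K,\qquad d=\dim X_K.
\]
This is a finite union of quotients of $\prod_{v\in S}G_v/\K_v$ by irreducible congruence lattices.
Let $\Delta_v\ge0$ be the Laplacian of the Killing metric on $G_v/\K_v$.
The invariant metrics are obtained by scaling the factors, and their Laplacians are
\[
\Delta_a=\sum_{v\in S}a_v\Delta_v,\qquad a\in\R_{>0}^S.
\]
Up to homothety, they form the open simplex $\Sigma=\{a\in\R_{>0}^S:\sum a_v=1\}$ of dimension $n-1$.

Let $N_a(T)$ be the number of eigenvalues $\le T^2$ of $\Delta_a$ on the cusp forms on $X_K$, counted with multiplicity.
(If $G$ is anisotropic, then every form is cuspidal.)
Below the order $T^{d-1}$, the first term of \eqref{eq: hormander} is no longer the right approximation.
We replace it by the Plancherel term $P_a(T)$ defined in \eqref{def: P}, which is $\vol(X_K)$ times
the integrated density of states of the symmetric space. The two differ by $O(T^{d-1})$ (cf.~\cite[\S8]{DKV}).

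\begin{theorem} \label{thm: main}
There is a constant $c>0$, depending only on the Dynkin type of $G$, such that the following holds with $\kappa=cn$, for every $K$ and every $\epsilon>0$.
\begin{enumerate}
\item For every $a\in\Sigma$,
\[
N_a(T)=P_a(T)+O\big(T^{d-1}+T^{d-\kappa+\epsilon}\big),\qquad T\ge1.
\]
\item For almost every $a\in\Sigma$,
\[
N_a(T)=P_a(T)+O\big(T^{d-\kappa+\epsilon}\big),\qquad T\ge1.
\]
\item Let $1<\delta<\kappa$. The set of $a\in\Sigma$ for which $N_a(T)-P_a(T)$ is not $O(T^{d-\delta})$ has Hausdorff dimension at most
$n+1-n/\delta$.
\end{enumerate}
The implied constants depend on $F$, $G$, $K$, $a$ and $\epsilon$.
\end{theorem}

Since $d\le n\dim G$, the remainder in (2) is $O(N_a(T)^{1-c'})$ with $c'>0$ independent of the field.
Letting $\delta$ tend to $1$ in (3), we get the following.

\begin{corollary}
For every Dynkin type, including $E_7$ and $E_8$, there is an integer $m_0$ with the following property.
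If $G$ is isotropic of this type and $[F:\Q]\ge m_0$, then \eqref{eq: hormander} holds for the cuspidal spectrum of every $X_K$
and every invariant metric. Moreover, $N_a(T)-P_a(T)$ is smaller than $T^{d-1}$ by a power of $T$
for all $a$ outside a subset of $\Sigma$ of Hausdorff dimension at most $1$.
\end{corollary}

When the continuous spectrum is absent or well understood, three factors already suffice.

\begin{theorem} \label{thm: sharp}
Theorem \ref{thm: main} holds with $\kappa=n/2$ in each of the following cases.
\begin{enumerate}
\item $G$ is anisotropic over $F$.
\item $n\ge2$ and $G$ has the properties \emph{(TWN+)} and \emph{(BD)} of \cite{FL1,FLM}.
\end{enumerate}
\end{theorem}

Both properties hold for $\SL_N$ \cite{FLM}.
Property (TWN+) is also proved in \cite{FL1} for inner forms of $\SL_N$, for $G_2$ and, using the endoscopic classification, for quasi-split classical groups.
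A proof of (BD) for all groups is given in the preprint \cite{GLMS}.

For example, take a Hilbert modular variety of a totally real field of degree $n\ge3$.
Here $d=2n$, and $P_a(T)$ is a polynomial of degree $n$ in $T^2$ up to a bounded error.
For almost every invariant metric, the number of Maass cusp forms is given by this polynomial up to
\[
O(T^{3n/2+\epsilon}),
\]
to be compared with $T^{2n-1}$ in \eqref{eq: hormander}.
In particular, the Weyl law then holds in all intervals $[T,T+H]$ with $H\ge T^{1-n/2+\epsilon}$.

\subsection{}
The proof has two parts.
The first is a trace formula for the cuspidal spectrum with error $O(T^{d-\kappa+\epsilon})$, valid for test functions of bounded support
(Theorem \ref{thm: trace}).
As in Miller's partial trace \cite{Mi}, we integrate the automorphic kernel over a large compact set.
As in \cite{FM}, the non-central terms are controlled by the decay of spherical functions.
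Each of the $n$ places contributes a factor $T^{-1/2}$, while a Hecke operator costs only a power of its norm, with an exponent that does not depend on $F$.
The non-cuspidal terms are then removed by the amplification argument of \cite{FL2}, which rests on the relation between
local parameters exploited in \cite{LV}. The gain on the geometric side allows us to use $T^{cn}$ primes.
We also replace the Stone--Weierstrass construction of \cite{FL2} by an explicit polynomial, so that $c$ is effective.

The second part goes beyond the logarithmic time scale, without estimating any long geodesics.
The spectrum of $\Delta_a$ is a linear projection of the joint spectrum of the commuting operators $\Delta_v$.
The Fourier transform of the joint spectrum is controlled at low frequencies by the trace formula.
At high frequencies it is small in mean square, only because the joint spectrum is not too concentrated at unit scale.
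This is enough for most projections.
The mechanism is that of Falconer's bound for exceptional projections \cite{Fa}.
Averaging over diagonal dilations is also familiar from lattice point counting, see e.g.~\cite{HIW}.

The method has clear limits. It does not exhibit an individual metric for which H\"ormander's bound can be improved,
and it does not decide whether the Killing metric is one. It gives no such improvement for $n\le2$.
The general constant $c$ is very small, and \eqref{eq: hormander} remains open for $E_7$ and $E_8$ over fields of small degree, such as $\Q$.

\subsection{}
Notation and standard facts are collected in \S\ref{sec: review}.
The geometric side is estimated in \S\ref{sec: geom}, and the amplifier is built in \S\ref{sec: padic}.
In \S\ref{sec: noncusp} we bound the non-cuspidal terms and deduce the trace formula.
Theorems \ref{thm: main} and \ref{thm: sharp} are proved in \S\ref{sec: weyl}.

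\section{Review of the pre-trace formula} \label{sec: review}

Implied constants may depend on $F$, $G$, $K$, $\epsilon$ and on auxiliary choices that are fixed once and for all.
It is only certain \emph{exponents} that must be independent of $F$, and we will point these out.
Put $m=[F:\Q]$, $D=\dim G$ and $[G]=G(F)\bs G(\A)$, and let $Z$ be the center of $G$.
For $v\mid\infty$, $\abs{\cdot}_v$ is the ordinary absolute value of $\R$ or $\C$.

\subsection{}
Fix a minimal $F$-parabolic subgroup $P_0=M_0U_0$, a maximal $F$-split torus $T_0\subset M_0$,
and a maximal compact subgroup $\K=\prod_v\K_v$ of $G(\A)$ in good position with respect to $T_0$.
Fix a basis $e_1,\dots,e_D$ of the Lie algebra of $G$ over $F$ consisting of $T_0$-eigenvectors, with weights $\beta_1,\dots,\beta_D$.
We regard $\Ad g$ as a matrix in this basis.

Call a prime $\ppp$ of $F$ \emph{good} if the following conditions hold.
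The lattice spanned by the $e_i$ at $\ppp$ is self-dual for the Killing form and is the Lie algebra of a reductive model of $G$;
the group of integral points of this model is $\K_\ppp$; and $\K_\ppp$ is a direct factor of $K$.
Almost all primes are good. For good $\ppp$, the group $\K_\ppp$ is the stabilizer of the lattice, and we give it volume $1$.
Let $\Hecke_\ppp$ be the spherical Hecke algebra at $\ppp$, and let $\Hecke$ be the restricted tensor product of these algebras over the good primes.
Let $\qqq$ be a product of good primes. We say that $h\in\Hecke$ has \emph{denominator $\qqq$} if
$\qqq\Ad g$ has integral entries for all $g$ in the support of $h$.

\subsection{}
We refer to \cite{He} for spherical analysis.
For $v\in S$ let $d_v\ge2$ and $r_v<d_v$ be the dimension and the rank of $X_v=G_v/\K_v$, and let $o_v$ be its base point.
Let $\aaa_v$ be a Cartan subspace containing $X_*(T_0)\otimes\R$.
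Put $\aaa=\oplus_v\aaa_v$ and $r=\dim\aaa$, and let $W$ and $\rho$ be the Weyl group and the half-sum of positive roots of $G_\infty$.
We norm $\aaa$ by the Killing form.
Spherical representations of $G_\infty$ are parameterized by $\mu\in\aaa_\C^*/W$, and the tempered ones by $\mu\in\iii\aaa^*/W$.
We call $\mu$ unitary if the representation is. In that case $\norm{\Re\mu}\le\norm\rho$ and $-\bar\mu\in W\mu$, and $\Delta_v$ acts on the spherical vector by
\[
\lambda_v(\mu)=\norm{\rho_v}^2-\norm{\Re\mu_v}^2+\norm{\Im\mu_v}^2\ge0.
\]
Write $\lambda(\mu)=(\lambda_v(\mu))_{v\in S}$.

Let $\hat f$ be the spherical transform of $f\in\Test$. It is inverted by integrating spherical functions against the Plancherel measure
$\beta(\mu)\,d\mu$ on $\iii\aaa^*$. We have $\beta=\prod_v\beta_v$ with
\begin{equation} \label{eq: beta}
\beta_v(\mu_v)\ll\norm{\mu_v}(1+\norm{\mu_v})^{d_v-r_v-1}.
\end{equation}
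Thus $\beta(\mu)\ll\tilde\beta(\mu):=\prod_v(1+\norm{\mu_v})^{d_v-r_v}$.
The main term of the Weyl law is
\begin{equation} \label{def: P}
P_a(T)=v_K\int_{\mu\in\iii\aaa^*:\ a\cdot\lambda(\mu)\le T^2}\beta(\mu)\,d\mu,\qquad v_K=\abs{Z(F)\cap K}\,\frac{\vol[G]}{\vol K}.
\end{equation}

By a theorem of Blomer--Pohl \cite[Theorem 2]{BP}, the spherical function with parameter $\mu\in\iii\aaa^*$ is
$\ll_B\prod_{v\in S}(1+\norm{\mu_v}\dist(o_v,g_vo_v))^{-1/2}$ for $g$ in any compact set $B\subset G_\infty$.
Hence, if $f$ is supported in $B$, then
\begin{equation} \label{eq: decay}
\abs{f(g)}\ll_B\Maj(f)\prod_{v\in S}\dist(o_v,g_vo_v)^{-\frac12},
\end{equation}
where
\[
\Maj(f)=\int_{\iii\aaa^*}\abs{\hat f(\mu)}\prod_{v\in S}(1+\norm{\mu_v})^{-\frac12}\,\beta(\mu)\,d\mu.
\]

\subsection{}
Let $A_0\subset T_0(F\otimes\R)$ be the diagonally embedded copy of $X_*(T_0)\otimes\R_{>0}$.
For $b\in A_0$ and a character $\alpha$ of $T_0$ we have a positive real number $b^\alpha$.
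Let $A_0^+$ be the set of $b$ with $b^\alpha\ge1$ for all positive roots $\alpha$.
The modulus function of $P_0(\A)$ is given on $A_0$ by $\modulus_0(b)=\prod_{i:\beta_i>0}b^{m\beta_i}$.

By reduction theory \cite{Bo}, \cite[I.2.1]{MW} we have $G(\A)=G(F)\Sg$ for a Siegel set $\Sg=\omega A_0^+b_0\K$,
where $b_0\in A_0$ and $\omega\subset U_0(\A)M_0(\A)^1$ is compact with non-empty interior.
Moreover, $\gamma\Sg$ meets $\Sg$ for only finitely many $\gamma\in G(F)$.
Let $b(x)$ be the $A_0^+$-component of $x\in\Sg$. Then $b(x)^{-1}x$ stays in a compact set, and
the image of the Haar measure of $\Sg$ under $x\mapsto b(x)$ is proportional to $\modulus_0(b)^{-1}db$.

For any compact set $C\subset G(\A)$ we have the familiar bound
\begin{equation} \label{eq: count}
\#\{\gamma\in G(F):b^{-1}\gamma b\in C\}\ll_C\modulus_0(b),\qquad b\in A_0^+.
\end{equation}
Indeed, the set of $x\in\Sg$ with $\norm{\log b(x)-\log b}\le1$ has measure $\gg\modulus_0(b)^{-1}$ and lies in $b\Omega$ for a fixed compact set $\Omega$.
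Its translates by the elements $\gamma$ in \eqref{eq: count} have bounded overlap and lie in $bC\Omega$.

For $L\ge1$ let $\Sg_L=\{x\in\Sg:\norm{\log b(x)}\le L\}$, and let $[G]_L$ be its image in $[G]$.
Fix a compact neighborhood $B_1=\prod_vB_{1,v}$ of the identity in $G_\infty$. Define a weight $w_L$ on $[G]$ by
\[
\int_{[G]}w_L(x)\Phi(x)\,dx=\frac1{\vol B_1}\int_{[G]_L}\int_{B_1}\Phi(xg)\,dg\,dx .
\]
It is compactly supported, $0\le w_L\le1$, and for some $c_0>0$ we have
\begin{equation} \label{eq: weight}
\int_{[G]}(1-w_L)\ll e^{-c_0L},\qquad\int_{\Sg_L}\modulus_0(b(x))\,dx\ll L^r.
\end{equation}

\subsection{}
Let $\mathbf e_K$ be the characteristic function of $K$ divided by $\vol K$. For $f\in\Test$ and $h\in\Hecke$ set
\[
J_L(f,h)=\int_{[G]}w_L(x)\sum_{\gamma\in G(F)}\big(f\otimes(\mathbf e_K*h)\big)(x^{-1}\gamma x)\,dx.
\]
Choose an orthonormal basis $(\phi_j)$ of the cusp forms on $X_K$ consisting of eigenfunctions of $\Test$ and $\Hecke$,
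with archimedean parameters $\mu_j$.
By the spectral decomposition (\cite[\S4]{Ar}, \cite{MW}), the sum over $\gamma$ equals
\[
\sum_j\hat f(\mu_j)\hat h(\phi_j)\abs{\phi_j(x)}^2+\int\hat f(\mu_\phi)\hat h(\phi)\abs{\phi(x)}^2\,d\phi.
\]
Here $d\phi$ is a positive measure on a family of non-cuspidal eigenfunctions on $X_K$, consisting of residual forms and unitary Eisenstein series,
and $\hat h(\phi)$ is the eigenvalue of $h$. All local parameters are unitary. Put
\[
m_{j,L}=\int_{[G]}w_L\abs{\phi_j}^2\in[0,1],\qquad d\nu_L(\phi)=\Big(\int_{[G]}w_L\abs\phi^2\Big)d\phi.
\]
Then
\begin{equation} \label{eq: spec}
J_L(f,h)=\sum_jm_{j,L}\hat f(\mu_j)\hat h(\phi_j)+\int\hat f(\mu_\phi)\hat h(\phi)\,d\nu_L(\phi).
\end{equation}

The sup-norm of a cusp form on $X_K$ is bounded by one of its $L^2$-Sobolev norms, of fixed order.
This follows from the Sobolev inequality and the standard estimates for the decay of cusp forms \cite[I.2.10--I.2.12]{MW}.
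Thus $\norm{\phi_j}_\infty^2\ll(1+\norm{\mu_j})^{N_0}$ for some $N_0$, and \eqref{eq: weight} gives
\begin{equation} \label{eq: mass}
1-m_{j,L}\ll(1+\norm{\mu_j})^{N_0}e^{-c_0L}.
\end{equation}
The numbers $N_0$ and $c_0$ may depend on $F$. This is harmless, because our other bounds are polynomial in $L$.

\section{An estimate for the geometric side} \label{sec: geom}

For $v\mid\infty$ and $g\in G_v$, let $\ell_v(g)$ be the largest absolute value of an entry of $\Ad g-1$.
If $\gamma\in G(F)$ is non-central, then $\ell_v(\gamma)\ne0$ for every $v$.

\begin{lemma} \label{lem: average}
Let $v\in S$ and let $B\subset G_v$ be compact. For all non-central $\gamma\in B$ we have
\[
\int_{B_{1,v}}\dist(go_v,\gamma go_v)^{-\frac12}\,dg\ll_B\ell_v(\gamma)^{-\frac12}.
\]
\end{lemma}

\begin{proof}
Identify $X_v$ with $\R^{d_v}$ by the exponential map, and put $\Psi_\gamma(z)=\gamma z-z$.
The integral is $\ll\int_C\norm{\Psi_\gamma(z)}^{-1/2}dz$ for a fixed cube $C$.
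The map $\Psi_\gamma$ depends smoothly on $\Ad\gamma$ and vanishes if $\Ad\gamma=1$, so its $C^2$-norm on $C$ is $\ll\ell_v(\gamma)$.

The Lie algebra of $G_v$ is simple and non-compact. Hence $\Ad G_v$ acts faithfully on $X_v$ by isometries, and therefore freely on the frame bundle.
It follows that $\Ad\gamma\mapsto(\Psi_\gamma(z),d\Psi_\gamma(z))$ is an injective immersion for each $z$. By compactness,
\[
\norm{\Psi_\gamma(z)}+\norm{d\Psi_\gamma(z)}\gg\ell_v(\gamma),\qquad z\in C,\ \gamma\in B.
\]
Divide $C$ into a fixed number of sufficiently small cubes. On each of them, either $\norm{\Psi_\gamma}\gg\ell_v(\gamma)$ throughout,
or one partial derivative of one coordinate of $\Psi_\gamma$ has absolute value $\gg\ell_v(\gamma)$ throughout.
The lemma follows, since $\abs t^{-1/2}$ is locally integrable on $\R$.
\end{proof}

\begin{lemma} \label{lem: sum}
Let $B\subset G_\infty$ be compact, let $h\in\Hecke$ have denominator $\qqq$, and put $Q=\Nm\qqq$.
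For $x\in\Sg$ let $\Gamma(x)$ be the set of non-central $\gamma\in G(F)$ such that $x^{-1}\gamma x\in B\times\operatorname{supp}(\mathbf e_K*h)$. Then
\[
\sum_{\gamma\in\Gamma(x)}\ \prod_{v\in S}\ell_v(x^{-1}\gamma x)^{-\frac12}\ll_BQ^{3D^2}\modulus_0(b(x)).
\]
\end{lemma}

\begin{proof}
Write $b=b(x)$. Since $b^{-1}x$ is bounded, for $\gamma\in\Gamma(x)$ and $v\mid\infty$ we have
\[
\ell_v(x^{-1}\gamma x)\asymp\ell_v(b^{-1}\gamma b)\ll1.
\]
The entries $\gamma_{ij}$ of $\Ad\gamma-1$ lie in $(\mathfrak c\qqq)^{-1}$ for a fixed ideal $\mathfrak c$.
The entries of $\Ad(b^{-1}\gamma b)-1$ are $b^{\beta_j-\beta_i}\gamma_{ij}$.

We first bound the size of $\Gamma(x)$. Let $\Lambda$ be the lattice spanned by the $e_i$ at the good primes.
If $g$ is in the support of $h$, then $\Ad(g)\Lambda$ is contained in $\qqq^{-1}\Lambda$, and by self-duality it contains $\qqq\Lambda$.
There are at most $Q^{2D^2}$ such lattices, because each is generated by $D$ vectors.
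So the support of $\mathbf e_K*h$ is covered by at most $Q^{2D^2}$ cosets $gK$.
If $\gamma,\gamma'\in\Gamma(x)$ give rise to the same coset, then $b^{-1}\gamma^{-1}\gamma'b$ lies in a fixed compact subset of $G(\A)$. By \eqref{eq: count},
\[
\#\Gamma(x)\ll Q^{2D^2}\modulus_0(b).
\]

Suppose that $\gamma_{ij}\ne0$ for some pair $(i,j)$ with $b^{\beta_j-\beta_i}\ge1$.
Then $\abs{\gamma_{ij}}_v\le\ell_v(b^{-1}\gamma b)\ll1$ for all $v\mid\infty$, and hence
\[
\prod_{v\in S}\ell_v(b^{-1}\gamma b)\gg\abs{\Nm\gamma_{ij}}\gg Q^{-1}.
\]
These elements contribute $\ll Q^{2D^2+1/2}\modulus_0(b)$.

For any other $\gamma\in\Gamma(x)$ we have $\Ad(b^{-t}\gamma b^t)\to1$ as $t\to\infty$.
Thus $\Ad\gamma$ lies in the unipotent radical of the standard parabolic subgroup of the adjoint group defined by $b$.
So $\Ad\gamma=\exp(\ad\xi)$ with $0\ne\xi=\sum_{\beta_i>0}\xi_ie_i$ and $\xi_i\in F$, and $\xi$ determines $\gamma$ up to $Z(F)$.
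In this case $G$ is isotropic, and $S$ contains all archimedean places.
Now $\ad\xi=\log\Ad\gamma$ is a polynomial of degree $<D$ in $\Ad\gamma-1$ without constant term. Therefore
\[
\xi_i\in\bbb^{-1},\qquad b^{-\beta_i}\abs{\xi_i}_v\ll\ell_v(b^{-1}\gamma b)\ll1,
\]
where $\bbb=\mathfrak c'\qqq^D$ for a fixed integral ideal $\mathfrak c'$.

For any $y_v>0$, the number of non-zero $\zeta\in\bbb^{-1}$ with $\abs\zeta_v\le y_v$ for all $v\mid\infty$ is
$\ll V:=\Nm\bbb\prod_vy_v^{[F_v:\R]}$.
Indeed, a non-zero element of $\bbb^{-1}$ has norm at least $1/\Nm\bbb$ in absolute value.
So there is no such $\zeta$ if $V<1$, and otherwise the region can be cut into $O(V)$ pieces, each containing at most one point of $\bbb^{-1}$.
A dyadic decomposition at each place now gives, for $y\ge1$,
\[
\sum_{\substack{0\ne\zeta\in\bbb^{-1}\\ \abs\zeta_v\ll y}}\ \prod_{v\mid\infty}(\abs\zeta_v/y)^{-\frac12}\ll y^m\Nm\bbb,
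\qquad\#\{\zeta\in\bbb^{-1}:\abs\zeta_v\ll y\}\ll y^m\Nm\bbb.
\]
Apply the first bound to a non-zero coordinate of $\xi$ and the second to the others, with $y=b^{\beta_i}$.
The total is $\ll(\Nm\bbb)^{\dim U_0}\modulus_0(b)\ll Q^{D^2}\modulus_0(b)$.
\end{proof}

Put $v_{K,L}=v_K\vol[G]_L/\vol[G]=v_K+O(e^{-c_0L})$.
The point of the next estimate is that the exponent of $\Nm\qqq$ is independent of $F$, whereas $\Maj(f)$ gains at every place of $S$.

\begin{proposition} \label{prop: geom}
If $f\in\Test$ is supported in a compact set $B$ and $h\in\Hecke$ has denominator $\qqq$, then for all $L\ge1$
\[
J_L(f,h)=v_{K,L}f(e)h(e)+O_B\big((\Nm\qqq)^{3D^2}L^r\norm h_\infty\Maj(f)\big).
\]
\end{proposition}

\begin{proof}
The finite group $Z(F)$ is contained in $\K_\infty$ and in $\K_\ppp$ for all good $\ppp$. It contributes the main term.
For non-central $\gamma$ and $x\in\Sg$, the integral $\int_{B_1}\abs{f(g^{-1}x^{-1}\gamma xg)}\,dg$ vanishes unless
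the archimedean component of $x^{-1}\gamma x$ lies in $B_1BB_1^{-1}$.
In that case it is $\ll\Maj(f)\prod_{v\in S}\ell_v(x^{-1}\gamma x)^{-1/2}$, by \eqref{eq: decay} and Lemma \ref{lem: average}.
Sum over $\gamma$ using Lemma \ref{lem: sum}, and integrate over $x\in\Sg_L$ using \eqref{eq: weight}.
\end{proof}

\section{An explicit non-archimedean amplifier} \label{sec: padic}

In this section $G$ is isotropic. A \emph{split prime} is a good prime $\ppp$ such that $G$ splits over $F_\ppp$.

\subsection{}
Let $\widehat T$ be the dual of a maximal torus of the split form of $G$, and let $W_G$ be the absolute Weyl group.
At a split prime, the Satake transform $\tau\mapsto\hat\tau$ identifies $\Hecke_\ppp$ with $\C[\widehat T]^{W_G}$.
The involution of $\Hecke_\ppp$ becomes $p^*(t)=\overline{p(\bar t^{-1})}$.
An eigenfunction $\phi$ has a Satake parameter $t_{\phi,\ppp}\in\widehat T/W_G$.
Unitary parameters are \emph{hermitian}, i.e., $\bar t^{-1}\in W_Gt$. For hermitian $t$ we have $p^*(t)=\overline{p(t)}$.

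For a proper parabolic subgroup $P=MU$ let $\eta_P$ be the sum of the absolute coroots attached to the roots in $U$.
It is a non-trivial cocharacter of the center of $M$, and it is defined over $F$ if $P$ and $M$ are.
Let $E\subset X^*(\widehat T)\setminus\{0\}$ be the set of all $W_G$-conjugates of the elements $\pm\eta_P$, as $P$ runs over the proper standard parabolic subgroups of the split form.
This finite set depends only on the root datum.

The following is a form of the observation of Lindenstrauss--Venkatesh \cite{LV}.

\begin{lemma} \label{lem: relation}
There is an ideal $\nnn$, depending on $K$, with the following property.
For every non-zero $\phi$ occurring in the integral in \eqref{eq: spec}, there are a maximal standard $F$-parabolic subgroup $P$
and a representative $\mu\in\aaa_\C^*$ of $\mu_\phi$ such that
\[
\prod_{v\mid\infty}\abs{\varpi}_v^{-\sprod{\mu_v}{\eta_P}}\in\{\eta(t_{\phi,\ppp}):\eta\in E\}
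\]
whenever $\ppp=(\varpi)$ is a principal split prime with $\varpi\equiv1\pmod\nnn$.
\end{lemma}

\begin{proof}
Since $\phi$ is not cuspidal, its constant term along some maximal standard $P=MU$ is non-zero.
The left translates of this constant term by $\eta_P(\A^\times)$ span a finite-dimensional space \cite[I.3.2]{MW}.
This space contains a function $\phi'\ne0$ such that
\[
\phi'(\eta_P(y)g)=\chi(y)\,\modulus_P(\eta_P(y))^{\frac12}\phi'(g),\qquad y\in\A^\times,
\]
for a quasi-character $\chi$ of $F^\times\bs\A^\times$.
The function $\phi'$ is left $U(\A)$-invariant and right $\K_\infty K$-invariant, and it has the same eigenvalues as $\phi$.
By the Iwasawa decomposition, $\chi(y)=1$ if $\eta_P(y)$ lies in all $\K$-conjugates of $\K_\infty K$.
Hence the conductor of $\chi$ divides a fixed ideal $\nnn$, and for $v\mid\infty$ the character $\chi_v$ factors through $\abs\cdot_v$.

Let $v$ be archimedean or a split prime. On functions on $U(F_v)\bs G_v/\K_v$, the spherical algebra of $G_v$
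acts through its constant term map to the spherical algebra of $M(F_v)$.
(For $v\mid\infty$ we mean the algebras of invariant differential operators.)
The second algebra is finite over the first. So in the variable at $v$, the function $\phi'$ generates a finite-dimensional module over the second algebra.
This module contains an eigenfunction. Its parameter lies in the Weyl orbit of the parameter of $\phi$, and restricts to $\chi_v$ along $\eta_P$.
Thus $\chi_v=\abs\cdot_v^{\sprod{\mu_v}{\eta_P}}$ for $v\mid\infty$, with a suitable representative $\mu$,
and $\chi_\ppp(\varpi)=\eta(t_{\phi,\ppp})$ for some $\eta\in E$.
The lemma now follows from $1=\chi(\varpi)=\chi_\ppp(\varpi)\prod_{v\mid\infty}\chi_v(\varpi)$.
\end{proof}

\subsection{}
The next statement takes the place of \cite[Proposition 3.4]{FL2}.

\begin{proposition} \label{prop: amp}
There are an integer $k\ge1$ and a number $\delta_1>0$, depending only on the root datum of $G$, with the following property.
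For every split prime $\ppp$ and every $z\in\C^\times$ there is a self-adjoint element $\tau=\tau_{\ppp,z}\in\Hecke_\ppp$ such that
\begin{enumerate}
\item $\tau(e)=0$, and $\norm\tau_2\ll1$ uniformly in $\ppp$ and $z$.
\item $\tau$ has denominator $\ppp^k$.
\item $\hat\tau(t)\ge1$ for every hermitian $t$ such that $\abs{\eta(t)/z-1}\le\delta_1$ for some $\eta\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will take $\delta_1\le\frac12$. Since $E=-E$, we may replace $z$ by $z^{-1}$ if necessary.
So it is enough to treat $\abs z\le1$ and to prove (3) under the assumption $\abs{\eta(t)-z}\le2\delta_1$.
Define elements of $\C[\widehat T]^{W_G}$ by
\[
p_z(t)=\prod_{\eta\in E}(z-\eta(t))=\sum_is_i(t)z^i,\qquad q_z=p_zp_z^*,\qquad H=\sum_is_is_i^*.
\]
For hermitian $t$ we have $q_z(t)=\abs{p_z(t)}^2$ and $H(t)=\sum_i\abs{s_i(t)}^2$.
If $z'=\eta(t)$ with $\eta\in E$, then $p_{z'}(t)=0$. If moreover $\abs{z'-z}\le2\delta_1$, then by the Cauchy--Schwarz inequality
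\begin{equation} \label{eq: small}
q_z(t)=\Big|\sum_is_i(t)(z^i-z'^i)\Big|^2\le C_1\delta_1^2H(t),
\end{equation}
where $C_1$ depends only on $\abs E$.

Let $\pl_\ppp$ be the spherical Plancherel measure at $\ppp$, a probability measure on the maximal compact subgroup $\widehat T^1$ of $\widehat T$.
By Macdonald's formula \cite{Mac}, its density is bounded below by a multiple of $\prod_\alpha\abs{1-\alpha^\vee(t)}$, uniformly in $\ppp$.
No $p_z$ vanishes identically on $\widehat T^1$, since $0\notin E$.
By compactness there is $c_1>0$ such that $\pl_\ppp(q_z)\ge2c_1$ for all $\ppp$ and all $\abs z\le1$.
Put $c_2=c_1/\max_{\widehat T^1}H$ and define $\tau$ by
\[
c_1\hat\tau=\pl_\ppp(q_z-c_2H)-(q_z-c_2H).
\]
Then $\tau(e)=\pl_\ppp(\hat\tau)=0$ and $\norm\tau_2^2=\pl_\ppp(\hat\tau^2)\ll1$.
We have $\pl_\ppp(q_z-c_2H)\ge c_1$, so (3) follows from \eqref{eq: small} once $C_1\delta_1^2\le c_2$.
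Finally, the characters of $\widehat T$ that occur in $\hat\tau$ belong to a finite set depending only on $E$.
By the triangularity of the Satake transform, $\tau$ is supported on the double cosets of a fixed finite set of cocharacters. This gives (2).
\end{proof}

\section{Local bounds and the non-cuspidal spectrum} \label{sec: noncusp}

\subsection{}
We use the archimedean test functions of \cite{DKV} and \cite[\S4]{FL2}.
Choose a $W$-invariant Paley--Wiener function $g$ on $\aaa_\C^*$ that is non-negative on $\iii\aaa^*$ and has $g(0)=2$.
After a dilation we may assume that its gradient has norm at most $\abs W^{-1}(\norm\rho+2)^{-1}$ on the tube $\norm{\Re\mu}\le\norm\rho$.
For $\mu\in\iii\aaa^*$ put $g_\mu=\sum_{w\in W}g(\cdot-w\mu)$, and define $f_\mu\in\Test$ by
$\hat f_\mu(\mu')=g_\mu(\mu')\overline{g_\mu(-\overline{\mu'})}$.

The functions $f_\mu$ are supported in a fixed compact set. For unitary $\mu'$ we have $\hat f_\mu(\mu')=\abs{g_\mu(\mu')}^2\ge0$.
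Since $g_\mu(\mu)\ge2$, we also have $\hat f_\mu(\mu')\ge1$ if $\mu'$ is unitary and $\norm{\Im(\mu'-\mu)}\le2$.
The rapid decay of $g$ gives
\begin{equation} \label{eq: fmu}
f_\mu(e)\ll\tilde\beta(\mu),\qquad\Maj(f_\mu)\ll\prod_{v\in S}(1+\norm{\mu_v})^{d_v-r_v-\frac12}\le(1+\norm\mu)^{d-r-\frac n2}.
\end{equation}
Say that a unitary parameter is \emph{near} $\mu$ if it has a representative $\mu'$ with $\norm{\Im(\mu'-\mu)}\le2$.

\begin{lemma} \label{lem: local}
For all $\mu\in\iii\aaa^*$ and $L\ge1$ we have
\[
\nu_L\{\phi:\mu_\phi\text{ is near }\mu\}\ll L^r\tilde\beta(\mu),\qquad
\#\{j:\mu_j\text{ is near }\mu\}\ll\tilde\beta(\mu)\log(2+\norm\mu)^r.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop: geom} and \eqref{eq: fmu}, $J_L(f_\mu,1)\ll L^r\tilde\beta(\mu)$.
All terms of \eqref{eq: spec} are non-negative, which gives the first bound.
For the second, take $L$ to be a large multiple of $\log(2+\norm\mu)$. By \eqref{eq: mass}, $m_{j,L}\ge\frac12$ for all $j$ in question.
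\end{proof}

\subsection{}
Let $k$ be as in Proposition \ref{prop: amp}. There are finitely many semisimple root data of a given Dynkin type, so we may assume that $k$ depends only on the type.
The constant of Theorem \ref{thm: main} is
\[
c=\frac1{12kD^2+2}.
\]

\begin{proposition} \label{prop: sieve}
For all $T,L\ge1$ we have $\nu_L\{\phi:\norm{\mu_\phi}\le T\}\ll L^rT^{d-cn+\epsilon}$.
\end{proposition}

\begin{proof}
We may assume that $G$ is isotropic and that $T$ is large. Put $Y=T^{cn}$.
Let $\prms$ be the set of good primes of norm at most $Y$, prime to $\nnn$, that split completely both in the ray class field modulo $\nnn$
and in a fixed Galois splitting field of $G$. By Chebotarev's theorem, $\abs\prms\gg Y/\log Y$.
Each $\ppp\in\prms$ has a generator $\varpi_\ppp\equiv1\pmod\nnn$.
By Dirichlet's unit theorem we may choose it so that $\log\abs{\varpi_\ppp}_v=O(\log Y)$ for all $v\mid\infty$.

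Fix a maximal standard $F$-parabolic subgroup $P$, and put
\[
z_\ppp(\mu)=\prod_{v\mid\infty}\abs{\varpi_\ppp}_v^{-\sprod{\mu_v}{\eta_P}},\qquad\mu\in\aaa_\C^*.
\]
The set $\{\mu:\norm\mu\le T,\ \norm{\Re\mu}\le\norm\rho\}$ can be covered by $O(T^r\log^{2r}Y)$ balls of radius at most $1$,
such that on the ball with center $\mu_0$ we have $\abs{z_\ppp(\mu)/z_\ppp(\mu_0)-1}\le\delta_1$ for all $\ppp\in\prms$.
For one of these balls set
\[
f=f_{\iii\Im\mu_0},\qquad\tau_\ppp=\tau_{\ppp,z_\ppp(\mu_0)},\qquad\theta=\sum_{\ppp\in\prms}\tau_\ppp.
\]
Let $\mathcal C$ be the set of $\phi$ with $\hat f(\mu_\phi)\ge1$ and $\hat\theta(\phi)\ge\abs\prms$.
By Lemma \ref{lem: relation} and Proposition \ref{prop: amp}, the sets $\mathcal C$ cover all non-zero $\phi$ with $\norm{\mu_\phi}\le T$,
as $P$ and the ball vary.

Since $\theta$ is self-adjoint, all terms of \eqref{eq: spec} are non-negative for the pair $(f,\theta*\theta)$. Hence
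\[
\abs\prms^2\nu_L(\mathcal C)\le J_L(f,\theta*\theta)=\sum_{\ppp,\ppp'\in\prms}J_L(f,\tau_\ppp*\tau_{\ppp'}).
\]
The function $\tau_\ppp*\tau_{\ppp'}$ has denominator $(\ppp\ppp')^k$, of norm at most $Y^{2k}$.
Its sup-norm is at most $\norm{\tau_\ppp}_2\norm{\tau_{\ppp'}}_2\ll1$, and it vanishes at $e$ if $\ppp\ne\ppp'$.
Proposition \ref{prop: geom} and \eqref{eq: fmu} therefore give
\[
\nu_L(\mathcal C)\ll\frac{T^{d-r}}{\abs\prms}+L^rY^{6kD^2}T^{d-r-\frac n2}\ll L^rT^{d-r}\,\frac{\log Y}Y,
\]
because $Y^{6kD^2+1}=T^{n/2}$. It remains to sum over the balls and over $P$.
\end{proof}

\subsection{}
For Theorem \ref{thm: sharp} we use a result of Jana--Kamber \cite[Theorem 2]{JK}, in the following special case.
Assume that $G$ has properties (TWN+) and (BD).
Let $P=MU$ be a standard parabolic subgroup, let $A_M\subset A_0$ be the part of $A_0$ that is central in $M$, and let $\pi$ be a cuspidal representation of $M(\A)$ trivial on $A_M$.
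Suppose that $\pi$ has trivial stabilizer in $W(M)=N_{G(F)}(M)/M(F)$.
Let $\varphi$ be a $\K_\infty K$-invariant unit vector in the space induced from the $\pi$-isotypic cusp forms.
Then, for Arthur's truncation operator $\Lambda^{\mathbf t}$ with sufficiently regular parameter $\mathbf t$ and any $\zeta_0\in\iii\aaa_M^*$,
\begin{equation} \label{eq: JK}
\int_{\zeta\in\iii\aaa_M^*:\ \norm{\zeta-\zeta_0}\le1}\norm{\Lambda^{\mathbf t}E(\varphi,\zeta)}_2^2\,d\zeta
\ll\big((1+\norm{\mathbf t})\log(2+\norm{\mu_\pi}+\norm{\zeta_0})\big)^{\dim A_M}.
\end{equation}
Here $\aaa_M$ is the Lie algebra of $A_M$, $\mu_\pi$ is the archimedean parameter of $\pi$, and $E(\varphi,\zeta)$ is the Eisenstein series.

\begin{proposition} \label{prop: twn}
If $G$ has properties \emph{(TWN+)} and \emph{(BD)}, then for all $T,L\ge1$
\[
\nu_L\{\phi:\norm{\mu_\phi}\le T\}\ll L^rT^{d-n+1+\epsilon}.
\]
\end{proposition}

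\begin{proof}
We may assume that $G$ is isotropic. The forms $\phi$ are the $E(\varphi,\zeta)$, where $\varphi$ runs over orthonormal bases of the spaces induced
from discrete representations $\pi$ of Levi subgroups $M$. We choose the bases compatibly with the decomposition into cuspidal and residual parts.
The case $M=G$ occurs only for residual $\pi$. There are three cases.

First let $\pi$ be residual. Then $\pi_v$ is non-tempered at every archimedean place (cf.~\cite{Wa}).
Indeed, by the square-integrability criterion \cite[I.4.11]{MW}, $\pi$ has a cuspidal exponent with non-zero real part.
As in Lemma \ref{lem: relation}, this exponent is a restriction of the local parameter at each $v\mid\infty$.
So $\mu=\mu_\phi$ satisfies $\Re\mu_v\ne0$ for all $v\in S$.
Since $w\mu_v=-\bar\mu_v$ for some $w$, necessarily non-trivial, each $\Im\mu_v$ lies on a wall.
Thus $\Im\mu$ lies in a finite union of subspaces of codimension $n$.

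Next let $\pi$ be cuspidal and fixed by some $1\ne w\in W(M)$. Choose an $F$-rational cocharacter $\eta$ of the center of $M$ with $\eta'=w\eta-\eta\ne0$.
The central character of $\pi$ is trivial on the image of $\eta'$. Hence $\sprod{\mu_v}{\eta'}/[F_v:\R]$ depends only on $\zeta$ and not on $v$,
for the natural representative $\mu$ of $\mu_\phi$. So $\Im\mu$ lies in a finite union of subspaces of codimension $n-1$.

In these two cases, the relevant values of $\Im\mu$ are covered by $O(T^{r-n+1})$ unit balls. By Lemma \ref{lem: local} they contribute $\ll L^rT^{d-n+1}$.

In the remaining case \eqref{eq: JK} applies. The support of $w_L$ is represented by elements of logarithmic height $O(L)$.
Let $\mathbf t$ be $L$ times a fixed, sufficiently regular point.
Then all terms of $\Lambda^{\mathbf t}\phi$ attached to proper parabolic subgroups vanish on the support of $w_L$, and so
$\int w_L\abs\phi^2\le\norm{\Lambda^{\mathbf t}\phi}_2^2$.
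The condition $\norm{\mu_\phi}\le T$ forces $\norm\zeta\ll T$ and $\norm{\mu_\pi}\ll T$.
By Donnelly's upper bound for the cuspidal spectrum \cite{Do}, the number of $\varphi$ with $\norm{\mu_\pi}\ll T$ is $O(T^{d_M})$, where
$d_M=\dim M_\infty/A_M(\K_\infty\cap M_\infty)$.
By the Iwasawa decomposition, $d_M+\dim A_M=d-m\dim U\le d-n$.
So this case contributes $\ll L^rT^{d-n+\epsilon}$.
\end{proof}

\subsection{}
From now on put $\kappa=n/2$ in the cases of Theorem \ref{thm: sharp}, and $\kappa=cn$ otherwise. In all cases $\kappa\le n/2$ and
\begin{equation} \label{eq: noncusp}
\nu_L\{\phi:\norm{\mu_\phi}\le T\}\ll L^rT^{d-\kappa+\epsilon}.
\end{equation}
This follows from Propositions \ref{prop: sieve} and \ref{prop: twn}, since $n-1\ge n/2$ for $n\ge2$, and $\nu_L=0$ for anisotropic $G$.

\begin{theorem} \label{thm: trace}
Let $B\subset G_\infty$ be compact and let $T\ge2$. Suppose that $f\in\Test$ is supported in $B$, and that
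$\abs{\hat f(\mu)}\le C_N(1+\norm\mu/T)^{-N}$ for all $N$ and all unitary $\mu$. Then
\[
\sum_j\hat f(\mu_j)=v_K\int_{\iii\aaa^*}\hat f(\mu)\beta(\mu)\,d\mu+O(T^{d-\kappa+\epsilon}).
\]
The implied constant depends on $f$ only through $B$ and the numbers $C_N$.
\end{theorem}

\begin{proof}
Compare \eqref{eq: spec} with Proposition \ref{prop: geom} for $h=1$ and $L=C\log T$.
We have $f(e)=\int\hat f\beta\ll T^d$ and $\Maj(f)\ll T^{d-n/2}$.
Applying \eqref{eq: noncusp} at the heights $2^iT$, $i\ge0$, gives $\int\abs{\hat f(\mu_\phi)}\,d\nu_L\ll L^rT^{d-\kappa+\epsilon}$.
Finally, by \eqref{eq: mass} and Lemma \ref{lem: local},
\[
\sum_j(1-m_{j,L})\abs{\hat f(\mu_j)}+\abs{(v_K-v_{K,L})f(e)}\ll T^{N_0+d+1}e^{-c_0L}.
\]
This is $O(1)$ if $C$ is large enough.
\end{proof}

\section{Weyl's law for the cuspidal spectrum} \label{sec: weyl}

Let $\sigma^+=\sum_j\delta_{\lambda(\mu_j)}$ be the counting measure of the joint cuspidal spectrum in $\R_{\ge0}^S$.
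Let $\sigma^-$ be the image of $v_K\beta(\mu)\,d\mu$ under $\lambda$, and put $\sigma=\sigma^+-\sigma^-$. Then
\[
N_a(T)-P_a(T)=\sigma\{\lambda:a\cdot\lambda\le T^2\}.
\]
By \eqref{eq: beta} and polar coordinates,
\begin{equation} \label{eq: density}
d\sigma^-(\lambda)\ll\prod_{v\in S}(1+\lambda_v)^{d_v/2-1}\,d\lambda.
\end{equation}

Call an even Schwartz function $g$ on $\R$ \emph{band-limited} if its Fourier transform is supported in $[-1,1]$.
Let $g$ and $g_v$, $v\in S$, be band-limited. By the finite propagation speed of the wave equation,
$g(\sqrt{a\cdot\lambda(\mu)})$ and $\prod_vg_v(\sqrt{\lambda_v(\mu)})$ are spherical transforms of functions in $\Test$.
These are supported in a compact set that depends at most on $a$.

\subsection{}
We first prove part (1) of Theorem \ref{thm: main}, by the usual Tauberian argument.
Fix $a$ and write $t=\sqrt{a\cdot\lambda}$. By \eqref{eq: density}, $\sigma^-\{T\le t\le T+1\}\ll(1+T)^{d-1}$.
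Let $\psi\ge0$ be band-limited with $\psi(0)>0$ and $\int\psi=1$.
Theorem \ref{thm: trace}, applied to $g(t)=\psi(t-T)+\psi(t+T)$, yields
\[
\sigma^+\{T\le t\le T+1\}\ll T^{d-1}+T^{d-\kappa+\epsilon},\qquad T\ge2.
\]
Now apply the theorem to $g=\mathbf 1_{[-T,T]}*\psi$.
For $t\ge0$ we have $g(t)-\mathbf 1_{[0,T]}(t)\ll_N(1+\abs{t-T})^{-N}$.
By the bounds for unit intervals, replacing $g$ by $\mathbf 1_{[0,T]}$ costs $O(T^{d-1}+T^{d-\kappa+\epsilon})$. This proves (1).

\subsection{}
Fix a compact subset $\Sigma_0$ of $\Sigma$, and choose $R_0$ such that $a_v\ge4/R_0$ for all $a\in\Sigma_0$ and $v\in S$.
Fix $\chi_0\in C_c^\infty(\R)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[0,R_0]$.
For $T\ge2$ let $\sigma_T^\pm$ be the image of $\prod_v\chi_0(\lambda_v/T^2)\,d\sigma^\pm(\lambda)$ under $\lambda\mapsto\lambda/T^2$.
Put $\sigma_T=\sigma_T^+-\sigma_T^-$ and
\[
\widehat{\sigma_T}(\xi)=\int e^{\iii\xi\cdot x}\,d\sigma_T(x),\qquad\xi\in\R^S.
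\]
The measures $\sigma_T^\pm$ are supported in a fixed compact set, and
\begin{equation} \label{eq: halfspace}
N_a(t)-P_a(t)=\sigma_T\{x:0\le a\cdot x\le t^2/T^2\},\qquad a\in\Sigma_0,\ 0\le t\le2T.
\end{equation}

\begin{lemma} \label{lem: fourier}
Let $0<\epsilon<1$.
\begin{enumerate}
\item If $\norm\xi\le T^{1-\epsilon}$, then $\widehat{\sigma_T}(\xi)\ll T^{d-\kappa+\epsilon}$.
\item If $R\ge T^{1-\epsilon}$, then $\int_{\norm\xi\le R}\abs{\widehat{\sigma_T}(\xi)}^2\,d\xi\ll R^nT^{2d-n+(n+2)\epsilon}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\widehat{\sigma_T}(\xi)=\int\prod_vh_v(\sqrt{\lambda_v})\,d\sigma(\lambda)$, where $h_v(t)=\chi_0(t^2/T^2)e^{\iii\xi_vt^2/T^2}$.
The function $h_v$ is even and supported in $\abs t\ll T$. In the situation of (1), its $i$-th derivative is $O_i(T^{-i\epsilon})$.
Let $\psi_1$ be a band-limited function whose Fourier transform is $1$ near the origin, and put $g_v=h_v*\psi_1$.
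By Taylor's formula, the vanishing of the higher moments of $\psi_1$ and its rapid decay,
\[
g_v(t)-h_v(t)\ll_NT^{-N}(1+\abs t)^{-N}
\]
for every $N$. Since $\sigma^\pm$ have polynomial growth, replacing each $h_v$ by $g_v$ changes the integral by $O(1)$.
Now (1) follows from Theorem \ref{thm: trace}.

For (2), we claim that every cube of side $1/T$ has $\sigma_T^\pm$-measure $\ll T^{d-n+\epsilon}$.
For $\sigma_T^-$ this is clear, since its density is $O(T^d)$ by \eqref{eq: density}.
For $\sigma_T^+$ we must count the $j$ with $\lambda_v(\mu_j)\in[u_v,u_v+T]$ for all $v$, where $u_v\ll T^2$.
For each such $j$, the unit ball around $\iii\Im\mu_j$ is contained in the region
\[
\mathcal R=\{\mu\in\iii\aaa^*:\big|\norm{\mu_v}^2-u_v\big|\le CT\text{ for all }v\in S\}
\]
with a fixed $C$. Integrating the second bound of Lemma \ref{lem: local} over $\mu\in\mathcal R$, we find that the number of these $j$ is
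\[
\ll T^\epsilon\int_{\mathcal R}\tilde\beta(\mu)\,d\mu\ll T^\epsilon\prod_{v\in S}\int_{t\ge0:\ \abs{t^2-u_v}\le CT}(1+t)^{d_v-1}\,dt
\ll T^\epsilon\prod_{v\in S}T^{d_v-1}.
\]
The last step uses $d_v\ge2$. This proves the claim.

It follows that $\sigma_T^++\sigma_T^-$ has total mass $\ll T^{d+\epsilon}$, and gives mass $\ll T^{d-n+(n+1)\epsilon}$ to any ball of radius $O(1/R)$.
Let $\Psi\ge0$ be a Schwartz function on $\R^S$ that is at least $1$ on the unit ball and has compactly supported Fourier transform. Then
\[
\int\abs{\widehat{\sigma_T}(\xi)}^2\Psi(\xi/R)\,d\xi=R^n\iint\hat\Psi(R(x-y))\,d\sigma_T(x)\,d\sigma_T(y)\ll R^nT^{2d-n+(n+2)\epsilon}.\qedhere
\]
\end{proof}

\begin{lemma} \label{lem: smoothing}
Let $\delta>0$, and put
\[
I_T(a)=\int_0^{T^\delta}\abs{\widehat{\sigma_T}(ua)}\,\frac{du}{1+u}.
\]
Then $\abs{N_a(t)-P_a(t)}\ll T^{d-\delta}+I_T(a)$ for all $a\in\Sigma_0$ and $0\le t\le2T$.
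\end{lemma}

\begin{proof}
Let $\sigma_a^\pm$ be the images of $\sigma_T^\pm$ under $x\mapsto a\cdot x$, and let $\sigma_a=\sigma_a^+-\sigma_a^-$.
The Fourier transform of $\sigma_a$ is $u\mapsto\widehat{\sigma_T}(ua)$, and $\sigma_a^-$ has density $O(T^d)$.
By \eqref{eq: halfspace} we have to bound $\sigma_a(I)$ for an interval $I\subset[0,4]$.

The Beurling--Selberg functions \cite{Va} are integrable functions $B^-\le\mathbf 1_I\le B^+$ with $\norm{B^\pm-\mathbf 1_I}_1\ll T^{-\delta}$,
whose Fourier transforms are supported in $[-T^\delta,T^\delta]$. These properties imply $\widehat{B^\pm}(u)\ll(1+\abs u)^{-1}$.
Hence $\sigma_a(B^\pm)\ll I_T(a)$. Since $\sigma_a^+\ge0$, we have
\[
\sigma_a(B^-)-\sigma_a^-(\mathbf 1_I-B^-)\le\sigma_a(I)\le\sigma_a(B^+)+\sigma_a^-(B^+-\mathbf 1_I).
\]
The terms involving $\sigma_a^-$ are $O(T^{d-\delta})$.
\end{proof}

\subsection{}
We can now finish the proof of Theorems \ref{thm: main} and \ref{thm: sharp}.
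Let $1<\delta<\kappa$, and let $\mathcal E_\delta\subset\Sigma$ be the Borel set of $a$ for which $N_a(T)-P_a(T)$ is not $O(T^{d-\delta})$.
Since $\delta<n/2$, we have $n+1-n/\delta<n-1$. Take any $s$ with
\[
n+1-n/\delta<s\le n-1.
\]
Let $\varrho$ be a probability measure, supported on a compact set $\Sigma_0\subset\Sigma$, that gives mass $O(y^s)$ to every ball of radius $y$.
We will show that $\varrho(\mathcal E_\delta)=0$.
By Frostman's lemma \cite[Theorem 8.8]{Ma}, this implies that $\mathcal E_\delta$ has dimension at most $s$, and hence proves part (3).

For $R\ge1$ let $\varrho_R$ be the image of the probability measure $R^{-1}du\,d\varrho(a)$ on $[R,2R]\times\Sigma_0$ under $(u,a)\mapsto ua$.
It is supported in $\norm\xi\le2R$. If $ua$ lies in a given unit ball, then $u=\sum_vua_v$ is determined up to $O(1)$, and $a$ up to $O(1/R)$.
So every unit ball has $\varrho_R$-measure $O(R^{-1-s})$.

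Since the measures $\sigma_T$ have uniformly bounded support, $\widehat{\sigma_T}=\widehat{\sigma_T}*\Phi$ for a fixed Schwartz function $\Phi$.
Therefore $\abs{\widehat{\sigma_T}}^2\ll\abs{\widehat{\sigma_T}}^2*\abs\Phi$, and
\[
\int\abs{\widehat{\sigma_T}}^2\,d\varrho_R\ll R^{-1-s}\int_{\R^S}\abs{\widehat{\sigma_T}(\xi)}^2(1+\norm\xi/R)^{-2n}\,d\xi.
\]
Suppose that $T^{1-\epsilon}\le R\le T^\delta$. Part (2) of Lemma \ref{lem: fourier}, applied with the radii $2^iR$, $i\ge0$, gives
\[
\int\abs{\widehat{\sigma_T}}^2\,d\varrho_R\ll R^{n-1-s}T^{2d-n+(n+2)\epsilon}\le T^{2d-n+\delta(n-1-s)+(n+2)\epsilon}.
\]
Our assumption on $s$ says exactly that $\delta(n-1-s)-n<-2\delta$. We also have $\delta<\kappa$.
So we may choose $\epsilon>0$ so small that the last exponent is at most $2(d-\delta-2\epsilon)$, and that $d-\kappa+\epsilon\le d-\delta-2\epsilon$.

Now split the integral $I_T(a)$ at $u=T^{1-\epsilon}$. On the lower range use part (1) of Lemma \ref{lem: fourier}, noting that $\norm a\le1$.
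Cover the upper range by $O(\log T)$ intervals $[R,2R]$ and apply the Cauchy--Schwarz inequality on each. We obtain
\[
\int I_T(a)\,d\varrho(a)\ll T^{d-\delta-2\epsilon}\log T\ll T^{d-\delta-\epsilon}.
\]
Consequently, the sum of $T^{\delta-d}I_T(a)$ over $T=2,4,8,\dots$ converges for $\varrho$-almost every $a$.
For such $a$, Lemma \ref{lem: smoothing} gives $N_a(t)-P_a(t)=O(t^{d-\delta})$ for all $t\ge1$. Thus $\varrho(\mathcal E_\delta)=0$, and (3) is proved.

If $\kappa\le1$, then part (2) is contained in part (1).
If $\kappa>1$, then each $\mathcal E_\delta$ with $1<\delta<\kappa$ has dimension less than $n-1$, and hence is a null set in $\Sigma$.
Letting $\delta$ tend to $\kappa$ along a sequence proves (2). \qed

\end{document}
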